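# Quantum Gibbs states are globally Markovian at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let ρ be the Gibbs state of a finite-range quantum spin system in any dimension D, at any inverse temperature β. For every partition of the system into regions A, B, C with r = dist(A,C), we prove

$$I(A:C|B)_\rho\le c\,(1+\beta)^{D+1}\min(|\partial A|,|\partial C|)\,e^{-c'\sqrt{r/(1+\beta)}} .$$

The best previous superpolynomial bound valid at all temperatures had a prefactor exponential in the boundary size. We also obtain stretched-exponential decay with a polynomial prefactor for exponentially decaying interactions. This proves the global Markov conjecture in the form stated by Kuwahara. The main tool is an averaging estimate for the modular operators of reduced states, which resembles quantum belief propagation in the modular form of Ejima and Ogata.

## 1. Introduction

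### 1.1 The problem and earlier results

Write S(A|B) = S(AB) − S(B) for the conditional entropy and I(A:C|B) = S(A|B) − S(A|BC) for the conditional mutual information. Let A, B, C partition a spin system, and put r = dist(A,C). For Gibbs states of classical or commuting Hamiltonians, I(A:C|B) vanishes once r exceeds the interaction range [1].

For noncommuting Hamiltonians, the *global Markov conjecture* asserts that at every temperature I(A:C|B) decays superpolynomially in r, with a prefactor at most polynomial in |A| and |C|. This is the formulation in Kuwahara [2, §II.A]. It is a quantum counterpart of the Hammersley–Clifford theorem. The question was raised earlier by Brandão and Kastoryano [3].

The conjecture is known in three settings:

- in one dimension (Kato–Brandão [4], Kuwahara [2]);
- at high temperature (Bakshi–Liu–Moitra–Tang [5], Kim–Yang–Lee [6]);
- under rapid-mixing or uniform-clustering hypotheses (Kato–Kuwahara [7], Rosa-Ruiz et al. [8]).

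For finite-range interactions at arbitrary temperature in dimension D ≥ 2, the known bounds are as follows, up to constant factors.

| Reference | Bound on the conditional mutual information |
|---|---|
| Kuwahara [2] | $\exp\big(c(\lvert A\rvert+\lvert C\rvert)-c'r/\log r\big)$ |
| Chen–Rouzé [9] | $\lvert A\rvert\lvert C\rvert\exp\big(c\min(\lvert A\rvert,\lvert C\rvert)-c'r\big)$ |
| Yang [10] | $\exp\big(c\min(\lvert\partial A\rvert,\lvert\partial C\rvert)-c'r\big)$ |

Yang also proves algebraic bounds of the form $|A|^{b+1}r^{-\nu}$ with ν < b. None of these bounds is small until r is at least of the order of the smaller boundary. A cube of side n in ℤ³ thus requires a shield of width of order n². We reduce this to order log² n.

### 1.2 Results

Let Λ = A ⊔ B ⊔ C be a finite set of sites, each carrying ℂ^d. Let

$$H=H_A+H_C+\sum_{Z\in\mathcal Z}h_Z,\qquad \rho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}.$$

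Here H_A and H_C are arbitrary self-adjoint operators on A and on C. The family 𝒵 consists of m subsets of Λ, each meeting B and having at most k sites. Each site lies in at most g of them, where g ≥ 1. The operator h_Z is self-adjoint and supported on Z, with ‖h_Z‖ ≤ 1.

A *chain* of length n is a sequence of distinct sets Z₁,…,Zₙ ∈ 𝒵 such that Z₁ meets A and consecutive sets share a site of B.

**Theorem 1.** *Suppose that every chain whose last set meets C has length at least r. Then for every β > 0,*

$$I(A:C|B)_\rho\le c_1\,\beta m\,\exp\Big(-\frac{c_2}{g}\sqrt{\frac r{1+\beta}}\Big),$$

*where c₁, c₂ > 0 depend only on d and k.*

On ℤ^D we use the sup-metric. For interactions of range R, let ∂A be the set of sites of A within distance R of a site of the system outside A.

**Theorem 2.** *In (a) and (b), let Λ = A ⊔ B ⊔ C be a finite subset of ℤ^D, let ρ be the Gibbs state of $H=\sum_{Z\subseteq\Lambda}h_Z$, and let r = dist(A,C).*

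*(a) If ‖h_Z‖ ≤ 1, and h_Z = 0 when diam Z > R, then*

$$I(A:C|B)_\rho\le c\,(1+\beta)^{D+1}\min(|\partial A|,|\partial C|)\,e^{-c'\sqrt{r/(1+\beta)}},$$

*with c, c′ > 0 depending only on d, D and R.*

*(b) If $\|h_Z\|\le e^{-\mu\operatorname{diam}Z}$ for some μ > 0, and h_Z = 0 when |Z| > k, then*

$$I(A:C|B)_\rho\le c\,\min(|A|,|C|)^{3/2}\,e^{-c'r^{a}},\qquad a=\frac1{2D(k-1)+3},$$

*with c, c′ > 0 depending only on d, D, k, μ and β.*

*(c) Let φ be any β-KMS state on ℤ^D of an interaction as in (a). Let A, B, C be disjoint finite sets such that A ∪ B contains every site at distance less than r from A. Then I(A:C|B)_φ obeys the bound in (a), with |∂A| in place of the minimum.*

No translation invariance, uniqueness of phase or decay of correlations is assumed.

Two consequences are immediate. First, the squashed entanglement between A and C is at most half of these bounds. Second, in case (a), the Fawzi–Renner theorem [11] shows that an erased region A can be recovered to error ε by a channel acting on a shell of width $O\big((1+\beta)\log^2((2+\beta)|\partial A|/\varepsilon)\big)$.

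We do not prove purely exponential decay with a polynomial prefactor. That stronger statement remains open at low temperature. For fixed A and r → ∞, the bound of [10] is better than ours.

### 1.3 Method

Hastings' quantum belief propagation [12] replaces an imaginary-time evolution by an average of real-time evolutions, which is controlled by the perturbation itself. Ejima and Ogata [13] showed that this is a statement about modular operators and needs no spatial structure. Our proof uses a similar average for the modular operators of reduced states, for which no Lieb–Robinson bound is available. The perturbation is then an operator whose expectation is a conditional mutual information.

The proof has three steps.

1. A suitably averaged Petz map changes local expectation values by an amount *linear* in local entropy differences (Sections 2 and 3). The usual recovery bounds give only a square root.
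2. By the Gibbs variational principle, the information about A that is missing from a region M is at most β times the energy cost of recovering A from M. This cost is a sum of local terms (Section 4).
3. We grow M at random from A, while reducing an auxiliary noise. The local entropy differences of step 1 are then bounded by the rate at which the missing information decreases. This gives a differential inequality (Sections 5 and 6).

We use data processing and strong subadditivity without comment. Inner products are linear in the second argument.

## 2. An averaging estimate for two modular operators

Let P and Q be positive definite matrices, and let p be a probability density on ℝ. Put

$$U(z)=Q^{-z}P^{z},\qquad \Theta=\log Q-\log P,\qquad Y_p=\int p(s)\,\big(1-U(\tfrac12+is)\big)\,ds .$$

For p(s) = 1/cosh(πs), expanding in eigenprojections of Q on the left and of P on the right gives

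$$Y_p=\int f(s)\,Q^{-is}\,\Theta\,P^{is}\,ds,\qquad\text{where}\quad\int f(s)e^{isx}ds=\frac{\tanh(x/2)}{x}.$$

This is the belief propagation transform of [12, 13], applied to Θ between the two modular flows. In those works the transform is bounded by the *norm* of the perturbation. We need a bound by its *expectation*, and for that we use a kernel with faster decay. From now on

$$p(s)=e^{-\pi s^2},\qquad Y=Y_p,\qquad\Theta[\xi]=\langle\xi,\Theta\xi\rangle .$$

**Lemma 3.** *Suppose ‖U(½+is)‖ ≤ 1 for all real s. Then Θ ≥ 0, and for all vectors ξ, ζ,*

$$|\langle\xi,Y\xi\rangle|\le9\,\Theta[\xi],\qquad|\langle\xi,Y\zeta\rangle|\le9\,(\Theta[\xi]+\Theta[\zeta]).$$

*Proof.* The function U is entire, bounded on the strip 0 ≤ Re z ≤ ½, and unitary on Re z = 0. By the three-lines theorem it is a contraction on the strip. Hence u(z) = ⟨ξ,(1−U(z))ξ⟩ has nonnegative real part there. Also u(0) = 0 and u′(0) = Θ[ξ] =: δ, so δ ≥ 0.

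If Re u vanishes at an interior point of the strip, then u ≡ 0 and the first bound is trivial. Otherwise we use the fact that z ↦ cot πz maps the open strip conformally onto the right half-plane. Thus Ψ(cot πz) = 1/u(z) defines a holomorphic self-map Ψ of that half-plane.

The Julia–Wolff–Carathéodory theorem says that $\lim_{x\to+\infty}\Psi(x)/x$ exists, is finite, and equals $\inf_{\operatorname{Re}w>0}\operatorname{Re}\Psi(w)/\operatorname{Re}w$. Here the limit is $\lim_{z\downarrow0}\tan(\pi z)/u(z)$. So δ > 0, the limit is π/δ, and

$$\frac1{|u(z)|}\ge\operatorname{Re}\frac1{u(z)}\ge\frac\pi\delta\operatorname{Re}\cot\pi z .$$

Since Re cot π(¼+is) = 1/cosh 2πs, we get |u(¼+is)| ≤ (δ/π) cosh 2πs.

Now shift the contour for $e^{\pi(z-1/2)^2}u(z)$ from Re z = ½ to Re z = ¼:

$$|\langle\xi,Y\xi\rangle|\le\frac\delta\pi\,e^{\pi/16}\int e^{-\pi s^2}\cosh(2\pi s)\,ds=\frac{e^{17\pi/16}}\pi\,\delta\le9\delta .$$

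The second bound follows by polarization, because $\sum_{j=0}^3\Theta[\xi+i^j\zeta]=4(\Theta[\xi]+\Theta[\zeta])$. ∎

## 3. A linear bound for the recovery map

Let ω be a state on AMX with ω_{AM} faithful. For z = ½+is put $N_s=\omega_{AM}^{\bar z}\,\omega_M^{-\bar z}$, and define

$$\mathcal R(\sigma)=\int p(s)\,N_s\,(1_A\otimes\operatorname{Tr}_A\sigma)\,N_s^*\,ds. \tag{1}$$

Since $\operatorname{Tr}_AN_s^*N_s=1_M$, this is a channel on AM. It erases A and rebuilds it from M by an average of rotated Petz maps [14, 15]. It satisfies 𝓡(ω_{AM}) = ω_{AM}. We extend it by the identity on all other systems.

For a unitary W on MX, put

$$G=\log\omega_{AM}-\log\omega_M,\qquad J(W)=\operatorname{Tr}\big[(\omega-W\omega W^*)\,G\big]. \tag{2}$$

**Lemma 4.** *If W acts on M, then J(W) ≥ 0. For all unitaries W and O on MX,*

$$\big|\operatorname{Tr}\big[O\,(\mathcal R-\mathrm{id})(W\omega W^*)\big]\big|\le9\big(4J(W)+J(OW)+J(O^*W)+6\,I(A:X|M)_\omega\big).$$

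*Proof.* Let ψ be a purification of ω on AMXE, with marginal ψ_{AE} on AE. For 0 < ε < 1 let σ_{AE} = (1−ε)ψ_{AE} + ε·1/dim(AE). Apply Section 2 on AMXE to

$$P=\omega_{AM}\otimes\sigma_E^{-1},\qquad Q=\omega_M\otimes\sigma_{AE}^{-1}.$$

We use two isometries introduced by Lin, Kim and Hsieh [16]. Let A₁, A₂, Ā be copies of A, and let Ω = Σᵢ|i⟩|i⟩ be the unnormalized maximally entangled vector. For z = ½+is define

$$V\xi=(N_s)_{A_1M}\,\big(\xi_{A_2MXE}\otimes\Omega_{A_1\bar A}\big),\qquad V'\xi=(\sigma_{AE}^{z}\sigma_E^{-z})_{A_2E}\,\big(\xi_{A_1MXE}\otimes\Omega_{A_2\bar A}\big).$$

The map V is an isometry because $\operatorname{Tr}_AN_s^*N_s=1$, and the same computation applies to V′. The operators on A₁M and A₂E commute, and contracting the two copies of Ω identifies A₁ with A₂. Therefore

$$V^*V'=\sigma_{AE}^z\,\sigma_E^{-z}\,\omega_M^{-z}\,\omega_{AM}^z=U(z).$$

In particular, Lemma 3 applies.

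The operator O acts on MX, so OV′ = V′O, and likewise for O\*. Put v = (V−V′)ξ. Expanding Vξ = V′ξ + v gives

$$\langle V\xi,OV\xi\rangle-\langle\xi,O\xi\rangle=\langle v,Ov\rangle-\langle\xi,(1-U(z))O\xi\rangle-\overline{\langle\xi,(1-U(z))O^*\xi\rangle}.$$

Moreover |⟨v,Ov⟩| ≤ ‖v‖² = 2 Re⟨ξ,(1−U(z))ξ⟩.

Take ξ = Wψ. The marginal of Vξ on A₁MX is $N_s(1_A\otimes\operatorname{Tr}_AW\omega W^*)N_s^*$. Integrating against p(s) and using Lemma 3, we get

$$\begin{aligned}\big|\operatorname{Tr}[O(\mathcal R-\mathrm{id})(W\omega W^*)]\big|&\le2|\langle\xi,Y\xi\rangle|+|\langle\xi,YO\xi\rangle|+|\langle\xi,YO^*\xi\rangle|\\&\le9\big(4\Theta[\xi]+\Theta[O\xi]+\Theta[O^*\xi]\big).\end{aligned}$$

The left side does not depend on ε. On the right side, Θ = −G − (log σ_{AE} − log σ_E). For any unitary W′ on MX, the vector W′ψ has marginal ψ_{AE} on AE. Also S(A|E)_ψ = −S(A|MX)_ω by purity. Hence

$$\lim_{\varepsilon\to0}\Theta[W'\psi]=J(W')+S(A|M)_\omega+S(A|E)_\psi=J(W')+I(A:X|M)_\omega .$$

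This proves the stated inequality. Taking X trivial and using Θ ≥ 0 gives J(W) ≥ 0 for W on M. ∎

The terms J are the reason for introducing noise. They measure how fast S(A|M) increases when errors are applied to M.

## 4. Missing information and energy cost

We return to the setting of Theorem 1. For K ⊆ B let 𝒫_K = (ℤ_d²)^K, viewed as a subgroup of 𝒫_B. For b ∈ 𝒫_B let W_b be the corresponding tensor product of Weyl (generalized Pauli) operators, and put $\mathrm{Ad}_b(\cdot)=W_b(\cdot)W_b^*$. We use three standard facts.

- W_aW_b is a phase times W_{a+b}, so Ad is a representation of 𝒫_B.
- Ad_b(W_a) = χ_a(b)W_a for a character χ_a, and χ_a(b) = 1 if a and b have disjoint supports.
- The W_a with a ∈ 𝒫_K form an orthonormal basis of the operators on K, for the normalized trace.

Let ν(K) ≥ 0 be given for each nonempty K ⊆ B. Independently for each K, draw a Poisson(ν(K)) number of independent uniform elements of 𝒫_K. Let b be the sum of all the elements drawn. For every character χ, the compound Poisson formula gives

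$$\mathbb E_b[\chi(b)\,\mathrm{Ad}_b]=\exp\Big(\sum_K\nu(K)\big(\operatorname*{avg}_{c\in\mathcal P_K}\chi(c)\,\mathrm{Ad}_c-\mathrm{id}\big)\Big). \tag{3}$$

Write ρ^b = Ad_b ρ and $\mathcal E_K=\operatorname{avg}_{c\in\mathcal P_K}\mathrm{Ad}_c$. The noisy state is

$$\omega=\mathbb E_b\,\rho^b=\exp\Big(\sum_K\nu(K)(\mathcal E_K-\mathrm{id})\Big)\rho. \tag{4}$$

It is faithful. Fix M ⊆ B, let 𝓡 be the channel (1) built from ω_{AM}, and define

$$\epsilon_Z=\mathbb E_b\operatorname{Tr}\big[\mathrm{Ad}_b(h_Z)\,(\mathcal R\rho^b-\rho^b)\big].$$

**Lemma 5.** *We have*

$$S(A|M)_\omega-S(A|BC)_\rho\le\beta\sum_{Z\in\mathcal Z}\epsilon_Z .$$

*Moreover:*

1. *|ε_Z| ≤ 2 for every Z;*
2. *ε_Z = 0 if Z does not meet A ∪ M;*
3. *$|\epsilon_Z|\le4\sum_{K\cap Z\ne\emptyset}\nu(K)$ if Z ⊆ A ∪ M.*

*Proof.* The recovery channel in (1) sends $\rho^b_{BC}$ to 𝓡ρ^b and ω_M ⊗ 1 to ω_{AM} ⊗ 1. Since $S(\rho^b_{BC})=S(BC)_\rho$, data processing gives

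$$-S(\mathcal R\rho^b)-\operatorname{Tr}[\mathcal R\rho^b\log\omega_{AM}]\le-S(BC)_\rho-\operatorname{Tr}[\rho^b\log\omega_M].$$

Average over b and use 𝓡(ω_{AM}) = ω_{AM}. This gives

$$\mathbb E_b\,S(\mathcal R\rho^b)\ge S(BC)_\rho+S(A|M)_\omega .$$

The state ρ^b is the Gibbs state of Ad_b(H), and its entropy is S(ρ). By the Gibbs variational principle,

$$S(\mathcal R\rho^b)-S(\rho)\le\beta\operatorname{Tr}\big[\mathrm{Ad}_b(H)(\mathcal R\rho^b-\rho^b)\big].$$

Terms supported outside A ∪ M contribute zero to the right side, because 𝓡 acts on AM. This removes H_C and proves item 2. A b-independent operator on AM contributes zero on average, because 𝓡 fixes ω_{AM}. This removes H_A and proves the main inequality.

Item 1 is clear. If Z ⊆ A ∪ M, the preceding observation lets us replace Ad_b(h_Z) by Ad_b(h_Z) − h_Z in ε_Z. This difference has norm at most 2. It vanishes unless an element was drawn for some K meeting Z, which proves item 3. ∎

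Taking M = ∅ and ν = 0 gives a form of the thermal area law [17]:

$$I(A:C|B)_\rho\le I(A:BC)_\rho\le2\beta m. \tag{5}$$

Next we estimate ε_Z for Z ⊆ B. With G as in (2), put

$$J(c)=\operatorname{Tr}[(\omega-\mathrm{Ad}_c\,\omega)G],\qquad J(K)=\operatorname*{avg}_{c\in\mathcal P_K}J(c),\qquad\eta(Z)=I(A:Z\setminus M\,|\,M)_\omega .$$

The number J(c) depends only on the restriction of c to M, so J(c) ≥ 0 by Lemma 4. Define also

$$(\Xi_Z\nu)(K)=\sum_{j\ge0}\frac{2^j}{j!}\sum_{\substack{K_1,\dots,K_j\text{ each meeting }Z\\ Z\cup K_1\cup\dots\cup K_j=K}}\nu(K_1)\cdots\nu(K_j). \tag{6}$$

The j = 0 term is 1 if K = Z and 0 otherwise.

**Lemma 6.** *For Z ∈ 𝒵 with Z ⊆ B,*

$$|\epsilon_Z|\le d^k\sum_K(\Xi_Z\nu)(K)\,\min\big\{2,\ 54\,(d^{2k}J(K)+\eta(Z))\big\}.$$

*If Z ⊆ M, the j = 0 term of (6) may be omitted.*

*Proof.* Expand $h_Z=\sum_{a\in\mathcal P_Z}\hat h(a)W_a$. By Parseval and Cauchy–Schwarz, Σ|ĥ(a)| ≤ d^k. We have

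$$\epsilon_Z=\sum_a\hat h(a)\operatorname{Tr}\big[W_a\,(\mathcal R-\mathrm{id})\,\mathbb E_b[\chi_a(b)\rho^b]\big].$$

All the maps Ad_c commute, so (3) and (4) give

$$\mathbb E_b[\chi_a(b)\rho^b]=\exp\Big(\sum_{K\cap Z\ne\emptyset}\nu(K)\operatorname*{avg}_{c\in\mathcal P_K}(\chi_a(c)-1)\,\mathrm{Ad}_c\Big)\omega .$$

Expand the exponential and use |χ_a − 1| ≤ 2. A sum of independent uniform elements of $\mathcal P_{K_1},\dots,\mathcal P_{K_j}$ is uniform on $\mathcal P_{K'}$, where K′ = K₁ ∪ … ∪ K_j. With F(a,c) = Tr[W_a(𝓡−id)(Ad_c ω)], we obtain

$$|\epsilon_Z|\le\sum_a|\hat h(a)|\sum_{j\ge0}\frac{2^j}{j!}\sum_{K_1,\dots,K_j\text{ meeting }Z}\ \prod_i\nu(K_i)\ \operatorname*{avg}_{c\in\mathcal P_{K'}}|F(a,c)| .$$

Trivially |F| ≤ 2. Apply Lemma 4 with X = Z∖M, O = W_a, and W the restriction of W_c to MX. It gives

$$|F(a,c)|\le9\big(4J(c)+J(c+a)+J(c-a)+6\eta(Z)\big).$$

Put K = Z ∪ K′. Each of c, c+a and c−a is uniform on a coset of $\mathcal P_{K'}$ in 𝒫_K, and there are at most d^{2k} cosets. Since J ≥ 0, its average over any one coset is at most d^{2k}J(K). This proves the bound.

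If Z ⊆ M, then F(a,0) = 0 because 𝓡 fixes ω_{AM}. So the j = 0 term vanishes. ∎

## 5. Choice of the noise

Lemma 6 bounds the effect of noise on given sets in terms of J on larger sets. We therefore need weights that reproduce themselves under (6). We construct them for sets of size up to a cutoff L. Put

$$\|w\|=\max_{x\in B}\sum_{K\ni x}e^{|K|}w(K).$$

**Lemma 7.** *For every integer L ≥ 1 there is a function w ≥ 0, supported on sets K ⊆ B with 1 ≤ |K| ≤ L, such that ‖w‖ ≤ 1 and*

$$\sum_Ke^{|K|}(\Xi_Zw)(K)\le e^{3k}\quad\text{for each }Z, \tag{7}$$

$$\sum_Z(\Xi_Zw)(K)=\lambda\,w(K)\quad\text{for }|K|\le L,\qquad\lambda=3e^{3k}gL. \tag{8}$$

*Here Z ranges over the members of 𝒵 contained in B.*

*Proof.* Let 𝒲 be the compact convex set of functions w ≥ 0 with the stated support and ‖w‖ ≤ 1. For w ∈ 𝒲 we have $\sum_{K\cap Z\ne\emptyset}e^{|K|}w(K)\le k$. So the left side of (7) is at most $e^k\sum_j(2k)^j/j!=e^{3k}$.

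Fix x ∈ B. If x lies in the union in (6), then it lies in Z or in one of the j sets K_i. Hence

$$\sum_{K\ni x}e^{|K|}\sum_Z(\Xi_Zw)(K)\le ge^{3k}+e^k\sum_{j\ge1}\frac{2^j\,j\,k^{j-1}}{j!}\sum_{K'\ni x}e^{|K'|}w(K')\,\#\{Z:Z\cap K'\ne\emptyset\}.$$

A set K′ in the support of w meets at most gL sets Z. So the right side is at most ge^{3k} + 2e^{3k}gL ≤ λ.

Therefore the continuous map $w\mapsto\lambda^{-1}1_{|K|\le L}\sum_Z\Xi_Zw$ sends 𝒲 into itself. By Brouwer's theorem it has a fixed point, which satisfies (8). ∎

The factor L in λ is the source of the square root in Theorem 1.

## 6. Proof of Theorem 1

Fix L ≥ 1 and let w be as in Lemma 7.

### 6.1 A growing region

We define M_t ⊆ B by first-passage percolation. Give each Z ∈ 𝒵 an independent delay θ_Z, uniform on (0,1), and start from M₀ = ∅.

- A set Z that meets A is activated at time α_Z = 0.
- Any other Z is activated at the first time α_Z ∈ (0,∞] at which it meets M_t.
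- At time α_Z + θ_Z the set Z *fires*, and Z ∩ B is added to M_t.

Below, 𝔼 and ℙ refer to the delays. Let T_x ∈ (0,∞] be the time at which x is added, and put $T_K=\min_{x\in K}T_x$.

Tracing activations backwards shows that every finite firing time is the sum of the delays along a chain. Different sets give different sums, so almost surely no two sets fire simultaneously.

We need three properties of this process, for Z ∈ 𝒵.

- **(G1)** If Z ⊆ B and x, y ∈ Z, then T_y ≤ T_x + 1.
- **(G2)** If Z meets A, then T_x ≤ 1 for all x ∈ Z ∩ B.
- **(G3)** If Z meets C and $t\le t_*:=r/(2ekg)$, then ℙ(Z meets M_t) ≤ e^{1−r/2}.

The first two hold because delays are at most 1. For (G3), suppose Z meets M_t. Then some chain Z₁,…,Zₙ has total delay at most t and Zₙ ∩ Z ∩ B ≠ ∅. Either Z occurs in this chain or it can be appended to it, so n ≥ r−1. There are at most (kg)ⁿ chains of length n whose last set meets Z. Each has total delay at most t with probability at most tⁿ/n!. Finally,

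$$\sum_{n\ge r-1}\frac{(kgt)^n}{n!}\le e^{1-r}e^{ekgt}\le e^{1-r/2}.$$

The noise on K starts to decay when M_t first meets K:

$$\nu_t(K)=w(K)\,e^{-(t-T_K)_+}.$$

This depends only on the history $(M_s)_{s\le t}$. Let ω_t, G_t, J_t and η_t be the objects of Section 4 for the pair (ν_t, M_t). Define

$$\gamma(t)=S(A|M_t)_{\omega_t}-S(A|BC)_\rho,\qquad\Gamma(t)=\mathbb E\,\gamma(t).$$

The marginal of ω_t on AM_t is obtained from ρ_{AB} by a channel on B. Data processing and (5) give

$$I(A:C|B)_\rho\le\gamma(t)\le I(A:BC)_\rho\le2\beta m. \tag{9}$$

Finally put

$$\mathcal D(t)=\sum_{K\cap M_t\ne\emptyset}\nu_t(K)J_t(K)+\sum_{\substack{Z\in\mathcal Z,\ Z\subseteq B\\Z\cap M_t\ne\emptyset}}\eta_t(Z)\ \ge0 .$$

### 6.2 The rate of decrease

**Lemma 8.** *For 0 ≤ t₁ < t₂ we have $\Gamma(t_1)-\Gamma(t_2)\ge\int_{t_1}^{t_2}\mathbb E\,\mathcal D(t)\,dt$. In particular, Γ is nonincreasing.*

*Proof.* The path t ↦ ω_t is continuous. Between firings M_t is constant, and (4) gives

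$$\dot\omega_t=\sum_{K\cap M_t\ne\emptyset}\nu_t(K)\,(\omega_t-\mathcal E_K\omega_t).$$

Hence, between firings,

$$\dot\gamma(t)=-\operatorname{Tr}[\dot\omega_tG_t]=-\sum_{K\cap M_t\ne\emptyset}\nu_t(K)J_t(K).$$

This accounts for the first sum in 𝒟.

At a firing, γ does not increase. When a set Z ⊆ B fires at time t, the drop is $\eta_{t-}(Z)$.

Fix such a Z and condition on all the other delays. These determine α_Z. They also determine the value $\tilde\eta_t$ of η_t(Z) in the modified process in which Z never fires. The two processes agree before time α_Z + θ_Z. So the conditional expectation of the drop caused by Z during (t₁,t₂] is

$$\int_{t_1}^{t_2}\tilde\eta_t\,1_{[\alpha_Z,\alpha_Z+1]}(t)\,dt .$$

The contribution of Z to 𝒟(t) is $\tilde\eta_t\,1_{[\alpha_Z,\alpha_Z+\theta_Z)}(t)$, which is at most this integrand. Take expectations and sum over Z. ∎

### 6.3 The reverse inequality

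**Lemma 9.** *Let c₃ = 162e^{3k+1}d^{3k} and c₄ = 2d^ke^{3k}. For $1\le t\le t_*$,*

$$\Gamma(t)\le c_3\,\beta gL\;\mathbb E\,\mathcal D(t)+c_4\,\beta m\,\big(e^{-t}+e^{-r/2}+e^{-L}\big).$$

*Proof.* Lemma 5 gives γ(t) ≤ βΣ_Z ε_Z. Since $t_*\ge1$, we have r > 2, so no Z meets both A and C. We treat three kinds of sets.

*Sets meeting A.* By (G2), Z ⊆ A ∪ M_t, and T_K ≤ 1 for every K meeting Z. Also $\sum_{K\cap Z\ne\emptyset}w(K)\le k/e$. Item 3 of Lemma 5 gives |ε_Z| ≤ 4ke^{−t}.

*Sets meeting C.* Items 1 and 2 of Lemma 5, together with (G3), give 𝔼|ε_Z| ≤ 2e^{1−r/2}.

*Sets contained in B.* By item 2, only those meeting M_t contribute. For such Z let τ_Z = Ξ_Z ν_t, with the j = 0 term omitted if Z ⊆ M_t. Clearly τ_Z ≤ Ξ_Z w. We claim that also

$$\tau_Z(K)\le e\cdot e^{-(t-T_K)_+}\,(\Xi_Zw)(K). \tag{10}$$

We check this term by term in (6).

- The j = 0 term is present only if Z has not fired. Then t < T_Z + 1, so $e\cdot e^{-(t-T_Z)_+}\ge1$.
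- For j ≥ 1, choose i minimizing $T_{K_i}$. Since K_i meets Z, (G1) gives $T_Z\ge T_{K_i}-1$, and so $T_K\ge T_{K_i}-1$. Hence $\nu_t(K_i)\le e\cdot e^{-(t-T_K)_+}w(K_i)$. For the other factors use ν_t ≤ w.

This proves (10). Combining it with (8) gives

$$\sum_Z\tau_Z(K)\le e\lambda\,\nu_t(K)\qquad\text{for }|K|\le L .$$

From (7) we get

$$\sum_K\tau_Z(K)\le e^{3k},\qquad\sum_{|K|>L}\tau_Z(K)\le e^{3k-L}.$$

Every K with τ_Z(K) > 0 contains Z, and so meets M_t. In Lemma 6, use the second entry of the minimum when |K| ≤ L and the first when |K| > L. This yields

$$\sum_{Z\subseteq B}|\epsilon_Z|\le54\,e\,d^{3k}\lambda\sum_{K\cap M_t\ne\emptyset}\nu_t(K)J_t(K)+54\,d^ke^{3k}\sum_{\substack{Z\subseteq B\\Z\cap M_t\ne\emptyset}}\eta_t(Z)+2d^ke^{3k-L}m .$$

The right side is at most c₃gL𝒟(t) + c₄me^{−L}. Add the three contributions and take expectations, noting that c₄ ≥ max(4k, 2e). ∎

### 6.4 Iteration

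We finish with an iteration of the kind known in elliptic regularity as hole filling. Choose

$$L=\Big\lfloor\sqrt{\frac r{4ekc_3\,g^2(1+\beta)}}\Big\rfloor,\qquad\ell=c_3(1+\beta)gL .$$

Suppose first that L ≥ 1. Then $L+L\ell\le2L\ell\le t_*\le r/2$. Put δ = 3c₄βme^{−L}. For $L\le t\le t_*$, Lemma 9 gives

$$\Gamma(t)\le\ell\,\mathbb E\,\mathcal D(t)+\delta .$$

Average this over an interval $[t,t+\ell]\subseteq[L,t_*]$. By Lemma 8,

$$\Gamma(t+\ell)\le\Gamma(t)-\Gamma(t+\ell)+\delta,\qquad\text{that is,}\qquad\Gamma(t+\ell)\le\tfrac12(\Gamma(t)+\delta).$$

Iterate L times, starting from t = L, and use (9):

$$I(A:C|B)_\rho\le\Gamma(L+L\ell)\le2^{-L}\cdot2\beta m+\delta\le(2+3c_4)\,\beta m\,2^{-L}.$$

If L = 0, the same final bound follows from (5). Theorem 1 follows with c₁ = 2(2+3c₄) and $c_2=(\log2)/\sqrt{4ekc_3}$. ∎

## 7. Proof of Theorem 2

If B′ ⊆ B and C′ = C ∪ (B∖B′), then I(A:C|B) ≤ I(A:C′|B′) by strong subadditivity. Also I(A:C|B) is symmetric in A and C. So we may shrink B, and it suffices to prove the bounds with prefactors depending on A.

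**(a)** We allow H to contain an additional arbitrary self-adjoint operator supported on C, since this is needed in (c). The parameters k and g are bounded in terms of D and R.

If r ≤ R, the claim follows from the area law [17], which gives I(A:BC) ≤ 2βg|∂A|.

If r > R, take B′ = {x ∈ B : dist(x,∂A) < r}. Then dist(∂A,C′) ≥ r. Every term that meets both A and its complement contains a site of ∂A. So the terms not meeting B′ lie inside A or inside C′, and every chain reaching C′ has length at least r/R.

Theorem 1 applies with m ≤ g(2r)^D|∂A|. It gives a bound of the form

$$c\,\beta\,|\partial A|\,r^D\,e^{-2c'\sqrt{r/(1+\beta)}}.$$

The claim follows because $r^De^{-c'\sqrt{r/(1+\beta)}}$ is at most a constant times (1+β)^D.

**(b)** We may assume r ≥ 2, since always I(A:C|B) ≤ 2|A| log d. Put R = r^a, so that 1 ≤ R < r. Take B′ = {x ∈ B : dist(x,A) < r}.

Let H′ be obtained from H by deleting the terms of diameter greater than R that meet A ∪ B′, and let ρ′ be its Gibbs state. A site lies in at most (2n+1)^{D(k−1)} sets of size at most k and diameter at most n. Hence

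$$\|H-H'\|\le c\,|A|\,r^De^{-\mu R/2}.$$

Apply Theorem 1 to H′ and the partition A, B′, C′. We can take g = (3R)^{D(k−1)} and m ≤ g(2r)^D|A|, and chains reaching C′ have length at least r/R. The choice of a gives $\sqrt{r/R}=R^{D(k-1)+1}$. Therefore

$$I(A:C'|B')_{\rho'}\le c\,|A|\,e^{-c'R}.$$

By Pinsker's inequality,

$$\|\rho-\rho'\|_1^2\le S(\rho\|\rho')+S(\rho'\|\rho)=\beta\operatorname{Tr}[(\rho-\rho')(H'-H)],$$

so ‖ρ−ρ′‖₁ ≤ β‖H−H′‖.

The Alicki–Fannes inequality [18] implies that any conditional entropy of A differs between ρ and ρ′ by at most $c|A|\,\|\rho-\rho'\|_1^{1/2}$. The two conditional mutual informations therefore differ by at most c|A|^{3/2}e^{−c′R}. This proves (b).

**(c)** By shrinking B we may assume that Λ₀ = A ∪ B is exactly the set of sites at distance less than r from A. Let H_∂ be the sum of the terms meeting both Λ₀ and its complement.

We use Araki's Gibbs condition and the perturbation formula for relative entropy ([19, §6.2], [20, Ch. 12]). They give a faithful state χ and a constant κ with two properties.

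- χ is the product of the Gibbs state of $\sum_{Z\subseteq\Lambda_0}h_Z$ and a state on the complement of Λ₀.
- S(σ‖φ) = S(σ‖χ) + βσ(H_∂) + κ for every state σ.

Take boxes Λₙ ↑ ℤ^D containing Λ₀, C and the support of H_∂. Let $\rho_n\propto\exp(\log\chi_{\Lambda_n}-\beta H_\partial)$. This is the Gibbs state of $\sum_{Z\subseteq\Lambda_n}h_Z$ plus an operator on Λₙ∖Λ₀. By the proof of (a), the required bound holds for $I(A:\Lambda_n\setminus\Lambda_0|B)_{\rho_n}$, and hence for $I(A:C|B)_{\rho_n}$.

It remains to show that ρₙ → φ on local observables. The state ρₙ minimizes $S(\sigma\|\chi_{\Lambda_n})+\beta\sigma(H_\partial)$ over states σ on Λₙ. Comparing with the restriction of φ gives

$$S(\rho_n\|\chi_{\Lambda_n})+\beta\rho_n(H_\partial)\le S(\varphi\|\chi)+\beta\varphi(H_\partial)=-\kappa .$$

Relative entropy is the supremum of its restrictions to finite regions. So every limit point σ of (ρₙ) satisfies S(σ‖χ) + βσ(H_∂) ≤ −κ. This says S(σ‖φ) ≤ 0, so σ = φ. ∎
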